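\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\bmu}{\overline\mu}

\begin{document}

\title[Periodic cubic fractional Schr\"odinger equation]{Global Cauchy Problem for the Periodic Cubic Fractional Schr\"odinger Equation in the Whole Energy-Subcritical Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the initial value problem (IVP) for the defocusing cubic fractional Schr\"odinger equation
$$iu_t=|D|^\alpha u+|u|^2u,\qquad u(x,0)=u_0(x),\qquad x\in\T,\ t\in\R,$$
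is globally well-posed in $H^s(\T)$, $s>1/2$, for every $1/2<\alpha<1$, and that the Sobolev norms of its solutions grow at most polynomially. Global regularity was known for $\alpha>2/3$. The exponent $\alpha=1/2$ is energy-critical.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the initial value problem (IVP)
\begin{align}
\left.\begin{array}{rl}
iu_t&\hspace{-2mm}=|D|^\alpha u+|u|^2u,\qquad\qquad x\in\T,\ t\in\R,\\
u(x,0)&\hspace{-2mm}=u_0(x),
\end{array}\right\}\label{NLS}
\end{align}
where $u$ is complex valued, $\T:=\R/2\pi\mathbb Z$, and $|D|^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. The flow preserves the mass $\|u\|_{L^2}^2$ and the energy
$$\frac12\big\||D|^{\alpha/2}u\big\|_{L^2}^2+\frac14\|u\|_{L^4}^4,$$
which together control the norm of $H^{\alpha/2}(\T)$. The scaling-critical Sobolev exponent is $(1-\alpha)/2$, so the energy is subcritical exactly when $\alpha>1/2$.\\

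For $\alpha<1$ the equation belongs to the family introduced by Majda, McLaughlin and Tabak \cite{MMT} to model wave turbulence in one dimension. Since $H^s(\T)$ is an algebra for $s>1/2$, the IVP \eqref{NLS} is locally well-posed in these spaces for every $\alpha$. The question is whether the solutions are global.\\

For $\alpha>1$ the energy controls the $L^\infty$ norm, and the answer is yes; see \cite{CHKL} for rougher data. For $\alpha=1$ global well-posedness (GWP) follows from a logarithmic Sobolev inequality; see G\'erard and Grellier \cite{GG}. For $\alpha<1$ dispersion is needed. The Strichartz estimates lose $(2-\alpha)/4$ derivatives, both on the line (Hong and Sire \cite{HS}) and on the circle, and this loss is smaller than $\alpha/2$ only if $\alpha>2/3$. In that range Thirouin \cite{Th} proved that smooth periodic solutions are global and grow at most polynomially. As far as we know, global regularity has remained open for $1/2<\alpha\leq2/3$. Our result covers this range.

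\begin{Theorem}\label{TP}
Let $1/2<\alpha<1$ and $s>1/2$. For every $u_0\in H^s(\T)$ the IVP \eqref{NLS} has a unique solution $u\in C(\R;H^s(\T))$. For each $T>0$ the map $u_0\mapsto u\in C([-T,T];H^s(\T))$ is Lipschitz on bounded sets, and
$$\|u(t)\|_{H^s}\leq C(1+|t|)^{c_\alpha s},$$
where $c_\alpha$ depends only on $\alpha$, and $C$ only on $\alpha$, $s$ and $\|u_0\|_{H^s}$.
\end{Theorem}

Global existence is a consequence of the following continuation criterion.

\begin{Theorem}\label{TC}
Let $0<\alpha<1$ and $\max\{1/6,(1-\alpha)/2\}<\sigma<1/2<s$. If a solution $u\in C([0,T^*);H^s(\T))$ of \eqref{NLS}, with $T^*<\infty$, is bounded in $H^\sigma(\T)$, then it extends beyond $T^*$.
\end{Theorem}

\begin{remark}
Theorem \ref{TP} does not include the critical exponent $\alpha=1/2$. We do not claim uniqueness for data which belong only to the energy space.
\end{remark}

The difficulty can be seen by rescaling. The part of $u$ at frequency $N$ becomes a wave of frequency one and mass $m\lesssim N^{1-2\alpha}$, which must be followed for a time $N^\alpha$. As $\alpha\to1/2$, this time is an arbitrarily large power of $1/m$. Moreover $\xi^\alpha$ is concave, so the rescaled equation is of focusing type, and the wave cannot be expected to disperse. For focusing cubic equations on the line, Ifrim and Tataru \cite{IT2} reach times of order $m^{-4}$, which would formally correspond to $\alpha\geq4/7$.\\

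Our subdivision of time resembles the one used by Bustamante, Jim\'enez Urrea and Mej\'ia \cite{BJM} for the periodic two-dimensional Benjamin-Ono equation, which goes back to \cite{BGT,KTz,IK}. One cuts time into intervals whose length depends on the frequency, proves an estimate on each of them, and adds these estimates to close an energy inequality. The addition costs the number of intervals. Here we cut repeatedly, into $K$ intervals at a time, and we add the estimates with a loss which is only a very small power of $K$ (Lemma \ref{L3-1}).\\

Two facts make this possible. First, since mass, momentum and energy are conserved, the transfer between frequencies in a small space-time box is controlled by the mass in the box times the variance of its frequencies. Second, the sum of these products over all boxes is Bony's interaction functional from kinetic theory \cite{Bo}, which has a bound independent of the number of boxes.\\

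We also use Tartar's div-curl identity \cite{Ta}, which is closely related to the bilinear virial identities of \cite{PV}. The quartic correction of the mass densities and the bootstrap on transversal bilinear estimates follow \cite{CKSTT,KT,IT1,IT2}. The iteration in Lemma \ref{cross} is in the spirit of \cite{Gu}.\\

Section 2 fixes the notation. Section 3 contains the time-frequency localized estimate. In Section 4 we deduce a bilinear estimate and an energy estimate for solutions of \eqref{NLS}, and in Section 5 we prove the theorems.

\section{Notation}

\subsection{} We write $D=-i\partial_x$, and regard periodic functions as functions on $\R$. From now on time is the first variable. If $B$ is an interval, a parallelogram, or a product of such sets, $\theta B$ is its dilate by $\theta$ about its center.

\subsection{} In Section 3, $n_*\geq30$ is a fixed integer and $K$ is a sufficiently large parameter. We set
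$$p:=3n_*+1,\qquad G:=K^{1/(2pn_*)},\qquad \Lambda_n:=K^{100}G^{2pn}\leq K^{101}\quad(n\leq n_*).$$
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ never depend on $K$, and \emph{fixed} means independent of $K$. A quantity is \emph{negligible} if it is $O(K^{-k})$ for every $k$. Negligible errors are omitted: each inequality in Section 3 holds, for every $k$, with an additional term $K^{-k}$ and a constant which may depend on $k$. All our sums have polynomially many terms, and all our factors have polynomial size, so this convention is consistent.

\subsection{} For a smooth symbol $a(\xi_1,\dots,\xi_{2k})$, $\cM[a]$ is the corresponding multilinear Fourier multiplier applied to $(v,\bar v,\dots,v,\bar v)$. Here $\xi_j$ is the frequency of the $j$-th copy of $v$, and $\cM[1]=|v|^{2k}$. We put
$$\Omega_w:=w(\xi_1)-w(\xi_2)+w(\xi_3)-w(\xi_4).$$

\subsection{} Let $g_\ell$ be the $L^2$-normalized Gaussian of width $\ell$. The phase-space (Husimi) density of $v$ is
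$$f(t,x,\xi):=|\mathcal Gv(t)(x,\xi)|^2,\qquad \mathcal Gv(x,\xi):=(2\pi)^{-1/2}\int_\R v(y)g_\ell(y-x)e^{-iy\xi}\,dy.$$
For a space-time parallelogram $B$ and a frequency interval $J$, consider the function $t\mapsto\iint_{B\times J}f\,dx\,d\xi$. We denote by $\mu(B\times J)$ its supremum, and by $\bmu(B\times J)$ its integral divided by the duration of $B$. Time is always restricted to the interval $I_0$ on which $v$ is defined.

\subsection{} For dyadic $\lambda$, write $v=\sum_Av_A$ using a smooth partition of unity subordinate to the frequency intervals $A=[(j-1)\lambda,(j+1)\lambda]$, $j\in\mathbb Z$. Two of these intervals form a \emph{$\lambda$-pair} if the distance between their centers lies in $[10\lambda,100\lambda]$. For functions $h_1,h_2$ we set
$$\cI_B(h_1,h_2):=\iiint_{(t,x),(t,y)\in B}\frac{|h_1(t,x)|\,|h_2(t,y)|}{1+|x-y|}\,dx\,dy\,dt .$$

\section{Localized Estimates}

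In this section we study a wave of frequency one. The main result, Lemma \ref{L3-1}, bounds the transfer between nearby frequencies on time intervals of any polynomial length. Corollary \ref{C3} is its periodic form, which is used in Section 4.\\

Let $\omega(\xi):=\xi^\alpha$, $0<\alpha<1$, and let $I_0$ be a compact interval with $|I_0|\leq K^{n_*}$. Let $v$ and $F$ be functions on $I_0\times\R$ bounded by $K^{n_*}$. We assume that $v$ has spectrum in $[0.4,1.6]$, and that
\begin{align}
iv_t=\omega(D)v+|v|^2v+F\qquad\text{at the frequencies in }[0.95,1.05].\label{model}
\end{align}
Fix a smooth cutoff $P^\flat$, equal to $1$ on $[0.95,1.05]$ and supported in $[0.9,1.1]$. The forcing and the interactions between separated frequencies are measured by
\begin{align}
\nu(B,J,\lambda_0):=\cI_B(F,P^\flat(D)v)+\sum_{\lambda\geq\lambda_0}\ \sum_{(A,A')}\cI_B(|v_A|^2,|v_{A'}|^2),\label{nu}
\end{align}
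where $(A,A')$ runs over the $\lambda$-pairs lying within distance $10^4\lambda$ of $J$. If subsets $B'$ of $B$ have bounded overlap, then $\sum_{B'}\nu(B',J,\lambda_0)\lesssim\nu(B,J,\lambda_0)$.\\

A \emph{cell} of width $r$ and duration $T$ is a set $Q=B\times J$ with
$$J=[\xi_0-r,\xi_0+r],\qquad B=\{|t-t_0|\leq T,\ |x-x_0-\omega'(\xi_0)(t-t_0)|\leq rT\},$$
where $t_0\in I_0$, $T\leq|I_0|$, $20J\subset[0.95,1.05]$ and $r^2T\geq K^{10}$. Fix a smooth $\beta$, equal to $1$ on $[-10,10]$ and supported in $[-11,11]$, and put
$$v_Q:=\beta\Big(\frac{D-\xi_0}r\Big)v,\qquad m(Q):=\sup_t\int_{10B}|v_Q|^2dx,\qquad \nu(Q):=\nu(10B,20J,r/G).$$

The substitution
$$v=re^{i(\xi_0x-\omega(\xi_0)t)}\,\widetilde v\big(r^2(t-t_0),\,r(x-x_0-\omega'(\xi_0)(t-t_0))\big)$$
defines the \emph{normalized variables} of $Q$. It preserves the form of \eqref{model}. The new symbol satisfies $\omega(0)=\omega'(0)=0$ and $|\omega''|\sim1$, and has bounded derivatives on $[-20,20]$. In these variables $J=[-1,1]$ and $B$ is a square. The quantities $m$, $\mu$, $\nu$, and the forms defined below, are all divided by $r$. The kernel of $\cI$ becomes $(r+|x-y|)^{-1}$, where $K^{-n_*}\leq r\leq1$.

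A function $\chi\in C_0^\infty(B)$ is \emph{adapted} to $B$ if, in normalized variables, $|\partial^k\chi|\lesssim_k(r^2T)^{-|k|}$. A smooth real weight $w$ with $|w^{(k)}|\lesssim_kr^{-k}$ on $20J$ is a \emph{bump} on $J$ if it is supported in $J$. It is a \emph{step} on $J$ if $(w''/\omega'')'$ is supported in $J$. Thus a step is a linear combination of $1,\xi,\omega$ on each side of $J$, and every bump is a step.\\

On the hyperplane $\xi_4=\xi_1-\xi_2+\xi_3$ we have
$$\Omega_w=-(\xi_1-\xi_2)(\xi_3-\xi_2)\,[w],\qquad [w]:=\int_0^1\!\!\int_0^1w''\big(\xi_2+\tau(\xi_1-\xi_2)+\tau'(\xi_3-\xi_2)\big)d\tau\,d\tau'.$$
Hence $\Omega_w=b_w\Omega_\omega$ there, where $b_w(\xi_1,\xi_2,\xi_3):=[w]/[\omega]$ is smooth near the diagonal. For a function $b$ of three variables let
$$b^\#:=b(\xi_1-\xi_2+\xi_3,\xi_4,\xi_5)-b(\xi_1,\xi_2-\xi_3+\xi_4,\xi_5)+b(\xi_1,\xi_2,\xi_3-\xi_4+\xi_5)-b(\xi_1,\xi_2,\xi_3).$$
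Let $\psi_r:=\psi(\frac{\xi_1-\xi_2}r)\psi(\frac{\xi_3-\xi_2}r)$, where $\psi$ is smooth, even, equal to $1$ on $[-0.01,0.01]$ and supported in $[-0.02,0.02]$. Let $\Psi_r$ be a fixed smooth function of the differences $(\xi_i-\xi_j)/r$, equal to $1$ if $\operatorname{diam}\{\xi_1,\dots,\xi_6\}\leq r/1000$ and to $0$ if this diameter exceeds $r/500$. For an interval $I\subset I_0$ we define
\begin{align*}
\cD(\chi,w,I)&:=\Big[\iint\chi wf\,dx\,d\xi\Big]_{\partial I}-\int_I\iint(\chi_t+\omega'(\xi)\chi_x)\,wf\,dx\,d\xi\,dt,\\
\cC_r(\chi,w,I)&:=\frac i2\int_I\!\int\chi\,\cM[\Omega_w\psi_r]\,dx\,dt,\qquad
\cS_r(\chi,w,I):=-\frac i2\int_I\!\int\chi\,\cM[b_w^\#\Psi_r]\,dx\,dt .
\end{align*}
When $f$ is used on a cell of width $r$, it is understood that $K^3\leq\ell r\leq K^7$.

The form $\cD$ measures the failure of free transport. For bumps the three forms agree up to errors (Lemma \ref{ident}). The form $\cS_r$ is linear in $w$, and it vanishes for $w=1,\xi,\omega$, since $b_w$ is then constant. For the same reason, if $w$ is a step on $J$, the symbol of $\cS_r$ is supported in $(2J)^6$.

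\begin{lemma}\label{L3-1} For $20\leq n\leq n_*$ the following statement holds.

$(S_n)$ Let $Q=B\times J$ be a cell with $r^2T\leq K^n$ and $m(Q)\leq r/\Lambda_n$. If $\chi$ is adapted to $B$, $w$ is a step on $J$ and $I\subset I_0$, then
\begin{align}
|\cS_r(\chi,w,I)|\lesssim\frac{\Lambda_nm(Q)}r\,\big(m(Q)+\nu(Q)\big).\label{main}
\end{align}
\end{lemma}

The proof needs several auxiliary results. The first five do not involve $(S_n)$.

\begin{lemma}\label{phase} Let $Q=B\times J$ be a cell, $w$ a bump on $J$, $\chi$ adapted to $B$, and $\theta>1$ fixed. Then $\mu(9Q)\lesssim m(Q)\lesssim\mu(12Q)$, and at each time
\begin{gather}
\int_B|w(D)v|^2dx+r^{-1}\sup_B|w(D)v|^2\lesssim\iint_{\theta Q}f\,dx\,d\xi,\label{bern}\\
\iint\chi wf\,dx\,d\xi=\operatorname{Re}\int\chi\,\bar v\,w(D)v\,dx+O(K^{-3}m(Q)).\label{wick}
\end{gather}
\end{lemma}
\begin{proof}
The map $\mathcal G$ is an isometry on $L^2$, and $v=\mathcal G^*\mathcal Gv$. Since $K^3/r\leq\ell\leq rT/K^3$, the part of $\mathcal Gv$ outside $\theta Q$ contributes negligibly to $w(D)v$ on $B$. Plancherel's theorem and Bernstein's inequality, applied to the other part, give \eqref{bern}, and likewise $m(Q)\lesssim\mu(12Q)$. Conversely, on $9Q$ the function $\mathcal Gv$ differs negligibly from $\mathcal G(1_{10B}v_Q)$.

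The left side of \eqref{wick} is the quadratic form with kernel
$$\check w(y-y')\int\chi(x)g_\ell(y-x)g_\ell(y'-x)\,dx=\check w(y-y')\Big(\chi(y)+O\Big(\frac\ell{rT}+\frac{|y-y'|}\ell\Big)\Big).$$
We may replace $v$ by $1_{10B}v_Q$ on both sides, and Schur's test gives \eqref{wick}.
\end{proof}

\begin{lemma}\label{dc} (Div-curl inequality; cf. \cite{Ta,Bo}). If $Z_i=(\rho_i,j_i)\in C_0^\infty(\R^2_{t,x})$, $i=1,2$, then
$$\Big|\iint(\rho_1j_2-\rho_2j_1)\,dx\,dt\Big|\leq\|\rho_1\|_{L^\infty_tL^1_x}\|\operatorname{div}Z_2\|_{L^1}+\|\rho_2\|_{L^\infty_tL^1_x}\|\operatorname{div}Z_1\|_{L^1}.$$
\end{lemma}
\begin{proof}
Let $U:=\int_{-\infty}^x\rho_1$ and $S:=\int_{-\infty}^x\operatorname{div}Z_1$. Then $\rho_1=U_x$ and $j_1=S-U_t$. So the integral equals $-\iint(U\operatorname{div}Z_2+S\rho_2)$.
\end{proof}

\begin{lemma}\label{sep} Use the normalized variables of a cell $Q=B\times J$. Let $k\in\{2,3\}$ and $K^{-3}\leq\rho\leq1$. Let $a$ be a symbol in $2k$ variables with $|\partial^ja|\lesssim\rho^{-|j|}$. Suppose that on its support $d:=\operatorname{diam}\{\xi_i\}\geq\rho$, and all the $\xi_i$ lie within $5d$ of an interval $J'$. Let $\chi$ be adapted to a square $B'\subset5B$ of side at least $K^{10}$. If $\cM[a]$ is formed with $v_Q$, then
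$$\Big|\int_I\!\int\chi\,\cM[a]\Big|\lesssim\rho^{-2k}m(Q)^{k-2}\,\nu(2B',J',\rho/1000).$$
\end{lemma}
\begin{proof}
Decompose each factor into frequency intervals of length about $\rho/1000$. There are $O(\rho^{-2k})$ terms, and each is an average of products of translates of the pieces. Since $\chi$ varies slowly, a term is negligible unless $|\xi_1-\xi_2+\dots-\xi_{2k}|\leq\rho/50$ on its support.

Order the frequencies of a remaining term as $y_1\leq\dots\leq y_{2k}$. If $y_{2k-1}-y_1\leq d/10$, the constraint gives $y_{2k}-y_1<d$, which is false. The same argument applies to $y_{2k}-y_2$. So there are two disjoint pairs of factors, each separated by at least $d/10$. We bound the other factors in $L^\infty$ by $m(Q)^{1/2}$ and apply the Cauchy-Schwarz inequality to the two pairs.

Two pieces at distance $\Delta$ are obtained, by convolution, from $O(1)$ $\lambda$-pairs with $\Delta/40<\lambda\leq\Delta/20$. The convolution kernels decrease rapidly, and they are dominated by the kernel of $\cI$. Hence the squared $L^2$ norm of the product is bounded by the corresponding terms of \eqref{nu}.
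\end{proof}

\begin{lemma}\label{ident} Let $Q=B\times J$ be a cell with $m:=m(Q)\leq K^{-3}r$. If $\chi$ is adapted to $B$ and $w$ is a bump on $J$, then
\begin{align}
\cC_r(\chi,w,I)&=\cS_r(\chi,w,I)+O\big(r^{-1}m(m+\nu(Q))\big),\label{CS}\\
\cD(\chi,w,I)&=\cS_r(\chi,w,I)+O\big(K^{-3}m+\nu(Q)\big).\label{DS}
\end{align}
\end{lemma}
\begin{proof}
We use normalized variables. At the frequencies in $[-2,2]$, $v_Q$ solves \eqref{model} with $F$ replaced by $F_Q:=F+|v|^2v-|v_Q|^2v_Q$. We claim that, if $P,P'$ are smooth multipliers supported in $[-2,2]$, then
\begin{align}
\iiint_{(t,x),(t,y)\in2B}\frac{|PF_Q(t,x)|\,|P'v(t,y)|}{1+|x-y|^2}\,dx\,dy\,dt\lesssim\nu(Q).\label{out}
\end{align}
The contribution of $F$ is bounded by the first term of \eqref{nu}. In the cubic part, let $L\geq10$ be the largest modulus of the three input frequencies. Since $|\xi_1-\xi_2+\xi_3|\leq2$, we may assume $|\xi_1|\geq0.4L$. Then $\xi_1$ is at distance at least $0.2L$ from $[-2,2]$, and $|\xi_2-\xi_3|\geq0.2L$. For each dyadic size of $L$ we split the inputs into $O(1)$ intervals. We pair the first input with $P'v$, and the second with the third, and argue as in Lemma \ref{sep}. Each scale $\lambda$ occurs for $O(1)$ sizes of $L$, so \eqref{out} follows.

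Let $b:=b_w\psi_1$. Up to negligible errors, all four frequencies in $\int\chi\cM[b]\,dx$ lie in $[-1.5,1.5]$. The equation therefore gives
$$\frac d{dt}\int\chi\cM[b]=\int\chi_t\cM[b]-i\int\chi\cM[\Omega_\omega b]-i\int\chi\cM[b^\#]+(\text{terms containing }F_Q),$$
where the forms are formed with $v_Q$. We integrate over $I$. By Bernstein's inequality, the boundary terms and the term with $\chi_t$ are $O(m^2)$. The symbol $\Omega_\omega b-\Omega_w\psi_1$ is a smooth multiple of $\xi_1-\xi_2+\xi_3-\xi_4$. It thus produces a factor $\chi_x$, and also contributes $O(m^2)$. The terms containing $F_Q$ are $O(m\nu(Q))$ by \eqref{out}. Finally $b^\#\Psi_1=b_w^\#\Psi_1$, and $b^\#(1-\Psi_1)$ contributes $O(m\nu(Q))$ by Lemma \ref{sep}. This proves \eqref{CS}.

Now we differentiate $\operatorname{Re}\int\chi\bar v\,w(D)v\,dx$. On our frequencies,
$$i[\omega(D),\chi]=\chi_x\omega'(D)+O(T^{-2}),\qquad [w(D),\chi]=O(T^{-1}).$$
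By symmetry, the cubic nonlinearity contributes $\frac i2\int\chi\cM[\Omega_w]$, up to the second commutator. Using \eqref{wick} and \eqref{out} we obtain
$$\cD(\chi,w,I)=\frac i2\int_I\!\int\chi\cM[\Omega_w]+O(K^{-3}m+m^2+\nu(Q)).$$
By Lemma \ref{sep}, the part $\Omega_w(1-\psi_1)$ contributes $O(\nu(Q))$. Together with \eqref{CS} this gives \eqref{DS}.
\end{proof}

The next lemma says that two nearly free beams with different velocities meet essentially once. It is stated for general densities because in Section 4 they will come from different frequencies of $u$.

\begin{lemma}\label{cross} For $i=1,2$, let $f_i\geq0$ be a density on $I_0\times\R\times2J_i$, with velocity $\omega_i'(\xi)$, and define $\mu_i,\bmu_i,\cD_i$ accordingly. Assume that $|\omega_i'|\lesssim1$, and that the ranges of $\omega_1'$ and $\omega_2'$ are at distance $\gtrsim1$. Let $\nu_i(B)$ be the measure of $\{(t,x,y):(t,x),(t,y)\in B\}$ for some positive measure. Let $L_0\leq L_1\lesssim|I_0|$, with $L_1/L_0$ at most a fixed power of $G$.

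Suppose that, for all fixed $1\leq\theta<\theta'\leq2$ and all squares $B$ centered in $I_0\times\R$ with $L_0\lesssim\operatorname{side}(B)\lesssim L_1$,
\begin{equation}\label{beam}
\begin{aligned}
\mu_i(B\times\theta J_i)&\lesssim\bmu_i(2B\times\theta'J_i)+\nu_i(2B),\\
|\cD_i(\chi,w,I_0)|&\lesssim G^{-1}\bmu_i(2B\times\theta'J_i)+\nu_i(2B),
\end{aligned}
\end{equation}
whenever $\chi$ is adapted to $B$ and $w$ is a bump on $\theta J_i$. Let $\Pi_\theta(B):=\mu_1(\bmu_2+\nu_2)+\mu_2(\bmu_1+\nu_1)$, evaluated on $B$ and $\theta J_i$. If $B_1$ is a square of side $L_1$, then for every boundedly overlapping family of equal squares $B\subset B_1$ of side at least $L_0$,
$$\sum_B\mu_1(B\times J_1)\,\mu_2(B\times J_2)\lesssim\Pi_2(CB_1).$$
\end{lemma}
\begin{proof}
Let the squares $B$ have side $L$ and lie in a square $B'$ of side at most $GL$. We show that, for fixed $\theta<\theta'$,
\begin{align}
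\sum_B\mu_1(B\times\theta J_1)\mu_2(B\times\theta J_2)\lesssim\Pi_{\theta'}(CB').\label{onestep}
\end{align}
This implies $\sum_B\Pi_\theta(B)\lesssim\Pi_{\theta'}(CB')$, and the lemma follows after a fixed number of iterations.

By the first inequality of \eqref{beam}, $\mu_1\mu_2\lesssim\bmu_1\bmu_2+\bmu_1\nu_2+\nu_1\mu_2$, with slightly larger sets on the right. The last two terms sum to $O(\Pi_{\theta'}(CB'))$. For the first term put
$$Z_i:=\chi_0\cdot\varphi_L*\Big(1_{I_0}\int(1,\omega_i')\,w_if_i\,d\xi\Big).$$
Here $\chi_0$ is a cutoff equal to $1$ on $B'$, $w_i\geq0$ is a bump equal to $1$ on the enlarged frequency interval, and $\varphi_L\geq0$ is a space-time mollifier which is $\gtrsim L^{-2}$ on a square of side $10L$. Since the velocities are separated, the determinant of $(Z_1,Z_2)$ has one sign, and the modulus of its integral is $\gtrsim\sum_B\bmu_1\bmu_2$.

The divergence of $Z_i$ has three parts. The part containing $\nabla\chi_0$ has $L^1$ norm $O(\bmu_i)$. The part coming from $\partial I_0$ is $O(\bmu_i+\nu_i)$ by the first inequality of \eqref{beam}. Both are evaluated on $CB'\times\theta'J_i$. The third part is bounded by a sum of terms $|\cD_i|$ over squares of side $L$. The values of $\bmu_i$ on these squares add up to $O(G)$ times its value on $CB'$. By the second inequality of \eqref{beam}, this part is also $O(\bmu_i+\nu_i)$. Lemma \ref{dc} now gives \eqref{onestep}.
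\end{proof}

The last two auxiliary results are consequences of $(S_n)$.

\begin{lemma}\label{stab} Assume $(S_n)$. Let $Q=B\times J$ be a cell with $K^{11}\leq r^2T\leq K^n$ and $m(Q)\lesssim r/(\Lambda_nG)$. Put $\nu'(Q):=\nu(10B,20J,r/G^2)$. Then, for adapted $\chi$ and bumps $w$,
\begin{align}
\mu(2Q)\lesssim\bmu(3Q)+\nu'(Q),\qquad|\cD(\chi,w,I)|\lesssim G^{-1}\bmu(3Q)+\nu'(Q).\label{st}
\end{align}
\end{lemma}
\begin{proof}
Fix $1\leq\theta<\theta'\leq3$, and let $\chi w$ be supported in $\theta Q$. Split it into $O(1)$ products attached to cells $Q'$, smaller than $Q$ by a fixed factor, with $12Q'\subset\theta'Q$. Then $m(Q')\lesssim\mu(\theta'Q)\lesssim r/(\Lambda_nG)$ and $\nu(Q')\leq\nu'(Q)$. By \eqref{DS} and \eqref{main},
\begin{align}
|\cD(\chi,w,I)|\lesssim G^{-1}\mu(\theta'Q)+\nu'(Q).\label{st1}
\end{align}
Now take $\chi w\geq0$ equal to $1$ on $\theta Q$ and supported in $\frac{\theta+\theta'}2Q$. Apply \eqref{st1} on the interval between $t'$ and $t$, and average in $t'$. This gives
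$$\mu(\theta Q)\lesssim\bmu(3Q)+\nu'(Q)+G^{-1}\mu(\theta'Q).$$
Iterating between $\theta=2$ and $\theta=3$ makes the last term smaller than any prescribed power of $K^{-1}$. This proves the first inequality of \eqref{st}. The second then follows from \eqref{st1}.
\end{proof}

\begin{lemma}\label{fine} Assume $(S_n)$. Use the normalized variables of some cell, with $\ell=K^6$. Fix $\eta>0$, and let $J_2\subset[-4,4]$ contain the $\eta$-neighborhood of an interval $J_1$. There are fixed $\delta,C_*>0$ with the following property. Let $B$ be a square of side $T$, with $K^{18}\leq T\lesssim\min\{K^n,|I_0|\}$, and let $K^{-2}\leq\rho\leq1$. Let $\mu,\bmu$ be evaluated on $C_*B\times J_2$. If $\mu\lesssim\rho/(\Lambda_nG^p)$, then
$$\nu(B,J_1,\rho G^{-3})\lesssim\nu(C_*B,J_2,\delta)+K^{30}\mu\bmu.$$
\end{lemma}
\begin{proof}
Let $\rho G^{-3n_*}\leq\lambda_0\leq\lambda<\delta$, so that $\lambda\geq K^{-2.1}$. Let $(A,A')$ be a $\lambda$-pair within $10^4\lambda$ of $J_1$, and let $J_1^+$ be the $10^5\delta$-neighborhood of $J_1$.

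We pass to the frame moving with the velocity of the center of $A$, and divide the space variable by $\lambda$. We apply Lemma \ref{cross} to the intervals $2A$ and $2A'$, with $L_0=K^{12}\lambda^{-2}$, $L_1\sim T$ and $\nu_i=\nu(\cdot,J_1^+,\lambda_0G^{-3})$. To check \eqref{beam}, cover the sets involved by cells whose width and duration are small fixed multiples of $\lambda$ and of the side. Lemma \ref{stab} applies to these cells, because $\mu\lesssim\lambda/(\Lambda_nG)$.

We split $\cI_B(|v_A|^2,|v_{A'}|^2)$ according to the size of $|x-y|$, and use \eqref{bern}.
\begin{itemize}
\item The region $|x-y|\leq\lambda L_0$ contributes $O(\lambda L_0\log K)\sum\mu_1\mu_2$, summed over squares of side $\sim L_0$.
\item For dyadic $L_0\leq L\leq T$, the region $|x-y|\sim\lambda L$ contributes $O(\lambda^{-1})\sum\mu_1\mu_2$, summed over squares of side $\sim L$.
\item The region $|x-y|\geq\lambda T$ contributes $O(\lambda^{-1}\mu\bmu)$.
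\end{itemize}
In the new variables $B$ is covered by $O(\lambda^{-1})$ squares of side $T$, and there are $O(\lambda^{-1})$ pairs at each scale. Therefore
\begin{align}
\nu(B,J_1,\lambda_0)\leq\nu(B,J_1,\delta)+CK^{30}\mu\,\big(\bmu+\nu(CB,J_1^+,\lambda_0G^{-3})\big).\label{fine1}
\end{align}
Here $K^{30}\mu\lesssim K^{-70}$. We apply \eqref{fine1} $n_*$ times, starting from $\lambda_0=\rho G^{-3}$. All the sets stay inside $C_*B\times J_2$ if $\delta$ is small and $C_*$ is large. In the last term, which carries a factor $O(K^{-70n_*})$, the pairs with $\lambda<\delta$ contribute $O(K^{n_*+10}\mu\bmu)$ by \eqref{bern}. The lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{L3-1}}
We argue by induction on $n$, in the normalized variables of $Q$. Write $m:=m(Q)$. If the duration is at most $K^{20}$, Bernstein's inequality gives $|\cS_1|\lesssim K^{20}m^3$. This proves $(S_{20})$.

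Assume $(S_n)$, and write $\Lambda:=\Lambda_n$. Let $Q$ have duration $KT$, with $K^{19}\leq T\leq K^n$, and suppose that
\begin{align}
m\leq1/\Lambda_{n+1}=1/(\Lambda G^{2p}).\label{small}
\end{align}
We take $\ell=K^6$ throughout. Cover $2B\cap(I_0\times\R)$ by $O(K^2)$ squares $B_z$ of side $2T$, centered in $I_0\times\R$, with bounded overlap and with an adapted partition of unity. Call $B_z$ \emph{interior} if its time interval is contained in $I_0$. For a large fixed $C$ put
$$e_z:=\nu(CB_z,[-4,4],1/G)+K^{30}m^2,\qquad\text{so that}\qquad\sum_ze_z\lesssim m+\nu(Q).$$
By Lemma \ref{fine} with $\rho=1$,
\begin{align}
\nu(C'B_z,[-3,3],G^{-3})\lesssim e_z\label{e1}
\end{align}
for the fixed constants $C'$ which occur below.

For $1\leq\theta\leq2$ and interior $B_z$, let $\Gamma_z(\theta)$ be the supremum of $|\cS_1(\chi,w,I_0)|$ over $\chi$ adapted to $B_z$ and steps $w$ on $[-\theta,\theta]$. Let $X(\theta)$ be the sum of $\Gamma_z(\theta)$ over the interior squares which meet $\theta B$. Only a fixed number of values of $\theta$ will be used, and the derivative bounds in this definition may depend on $\theta$. Fix $1\leq\theta<\theta'\leq2$, and put $\eta:=\theta'-\theta$.\\

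\emph{Step 1: the estimate on one square.}
Let $J_1,J_2,J_3$ be the neighborhoods of $[-\theta,\theta]$ of radii $\eta/8$, $\eta/4$, $\eta/2$. Let $\phi\geq0$ be a bump on $[-\theta',\theta']$ equal to $1$ on $J_3$. Fix constants $1\ll C_1\ll C_2\ll C_3$, and define
\begin{gather*}
m_z:=\mu(C_2B_z\times J_2)\lesssim m,\qquad \overline m_z:=\frac1T\iint_{C_3B_z}\int\phi f\,d\xi\,dx\,dt,\\
V_z:=\min_{\zeta}\frac1T\iint_{C_3B_z}\int(\xi-\zeta)^2\phi f\,d\xi\,dx\,dt\lesssim m.
\end{gather*}
Let $\zeta\in[-2,2]$ attain the minimum. We claim that
\begin{align}
\Gamma_z(\theta)\lesssim\Lambda G^p\big(\overline m_zV_z+me_z+K^{-2}m^2\big).\label{box}
\end{align}
Lemma \ref{stab}, on $O(1)$ cells of fixed width, and \eqref{e1} give $m_z\lesssim\overline m_z+e_z$. So it is enough to prove \eqref{box} with $m_z$ in place of $\overline m_z$.

Put
$$\rho_0:=\max\{K^{-2},\Lambda G^pm_z\}.$$
By \eqref{small}, $\rho_0\lesssim G^{-p}$. Lemma \ref{fine} with $\rho=\rho_0$ gives
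\begin{align}
\nu(C_1B_z,J_1,\rho_0G^{-3})\lesssim e_z.\label{e2}
\end{align}
Let $\widetilde w$ be a step of width $\rho\gtrsim\rho_0$ on a subinterval of $J_1$, or a step of fixed width $\rho\leq 1$ on a subinterval of $[-3,3]$. The symbol $b_{\widetilde w}^\#(\Psi_1-\Psi_\rho)$ is $O(\rho^{-2})$ and is smooth at scale $\rho$. On its support the diameter $d$ is at least $\rho/1000$, and all frequencies lie within $5d$ of the interval of $\widetilde w$. Hence Lemma \ref{sep}, \eqref{e1} and \eqref{e2} give
\begin{align}
\cS_1(\chi,\widetilde w,I)=\cS_\rho(\chi,\widetilde w,I)+O(K^{20}me_z).\label{conv}
\end{align}

Let $w$ be a step on $[-\theta,\theta]$. Let $q$ be the linear combination of $1,\xi,\omega$ which agrees with $w$ to second order at $\zeta$. Let $w_0$ be the product of $w-q$ with a cutoff which equals $1$ for $|\xi-\zeta|\leq\rho_0$ and $0$ for $|\xi-\zeta|\geq2\rho_0$. Then $\rho_0^{-3}w_0$ is a bump of width $2\rho_0$, and
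\begin{align}
|w_0(\xi)|\lesssim\rho_0(\xi-\zeta)^2.\label{core}
\end{align}
Note that $w_0=0$ if $\zeta$ is farther than $2\rho_0$ from $[-\theta,\theta]$.

The function $h:=((w-w_0)''/\omega'')'$ vanishes for $|\xi-\zeta|\leq\rho_0$. It is supported within $4\rho_0$ of $[-\theta,\theta]$, and $|h^{(k)}|\lesssim|\xi-\zeta|^{-k}$. Split $h$ by a Whitney partition of unity, in which the width $\rho_j$ of each interval is about $10^{-4}\eta$ times its distance from $\zeta$. Integrating each piece we obtain
\begin{align}
w=w_0+\sum_j\rho_j^3w_j\qquad\text{modulo }\operatorname{span}\{1,\xi,\omega\}.\label{dec}
\end{align}
There are $O(\log K)$ terms, and $w_j$ is a step of width $\rho_j\gtrsim\rho_0$. The $100$-fold dilate of its interval lies in $J_1$, at distance $\gtrsim\rho_j$ from $\zeta$. The span does not contribute to $\cS_1$. By \eqref{conv}, each remaining term may be estimated with the form of its own width.

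For $w_j$, split $\chi$ into $O(\rho_j^{-1})$ functions adapted to boundedly overlapping cells $Q'$ of width $\rho_j$ and duration $T$. These cells satisfy $m(Q')\lesssim m_z\lesssim\rho_j/(\Lambda G^p)$. Cover each $12Q'$ by $O(1)$ cells of the same dimensions and apply Lemma \ref{stab}. All the frequencies involved are at distance $\gtrsim\rho_j$ from $\zeta$, so \eqref{e2} gives
$$\sum_{Q'}\big(m(Q')+\nu(Q')\big)\lesssim\rho_j^{-2}V_z+e_z.$$
By $(S_n)$ it follows that
$$\rho_j^3|\cS_{\rho_j}(\chi,w_j,I_0)|\lesssim\Lambda m_z(V_z+e_z).$$
Since $\log K\lesssim G$, the sum over $j$ satisfies \eqref{box}.

For $w_0$ we split $\chi$ in the same way, into $O(\rho_0^{-1})$ pieces, and distinguish two cases.

(i) If $\rho_0=K^{-2}$, then $(S_n)$ gives
$$|\cS_{2\rho_0}(\chi,w_0,I_0)|\lesssim\rho_0^2\Lambda m(\rho_0^{-1}m+e_z)\lesssim\Lambda m(K^{-2}m+e_z).$$

(ii) If $\rho_0=\Lambda G^pm_z$, we use \eqref{DS} instead, and obtain
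$$|\cS_{2\rho_0}(\chi,w_0,I_0)|\lesssim|\cD(\chi,w_0,I_0)|+\rho_0^2(K^{-3}m+e_z).$$
As $B_z$ is interior, $\cD$ has no boundary terms. So $|\cD(\chi,w_0,I_0)|\lesssim\rho_0V_z$ by \eqref{core}.

In both cases the bound is of the required size. This proves \eqref{box}.\\

\emph{Step 2: the sum over the squares.}
Let $\chi_0$ be adapted to $(\theta+\eta/2)B$ and equal to $1$ on $(\theta+\eta/4)B$. Let $\varphi_T\geq0$ be a space-time mollifier at scale $T$ which is $\gtrsim T^{-2}$ on a square of side $10C_3T$. Put $g:=\varphi_T*(1_{I_0}\phi f)$ and
$$Z_1:=\chi_0\int(1,\omega'(\xi))\,g\,d\xi,\qquad Z_2:=\chi_0\int(1,\omega'(\xi))\,\xi g\,d\xi.$$
Then
$$\det(Z_1,Z_2)=\frac{\chi_0^2}2\iint(\xi-\xi')(\omega'(\xi)-\omega'(\xi'))\,g(\xi)g(\xi')\,d\xi\,d\xi'.$$
This determinant has one sign, because $|\omega''|\sim1$. Its modulus is $\gtrsim T^{-2}\overline m_zV_z$ on each square $B_z$ which meets $\theta B$. The first components of $Z_1$ and $Z_2$ are $O(m)$ in $L^\infty_tL^1_x$.

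We estimate $\|\operatorname{div}Z_i\|_{L^1}$. The terms coming from $\nabla\chi_0$ and from $\partial I_0$ are $O(m)$. The rest is bounded by $\sum_z\sup_\chi|\cD(\chi,w,I_0)|$, where $w$ is $\phi$ or $\xi\phi$, $\chi$ is adapted to $B_z$, and $B_z$ meets $\theta'B$. Split $w$ into bumps of width $1/100$. For an interior square, \eqref{DS}, \eqref{e1} and \eqref{conv} give
$$|\cD(\chi,w,I_0)|\lesssim\Gamma_z(\theta')+K^{-3}m+e_z.$$
The other squares lie in $O(1)$ time layers of thickness $T$. On each layer the values of $\bmu$ add up to $O(m)$. By \eqref{st}, these squares contribute $O(m+\sum_ze_z)$. Lemma \ref{dc} therefore gives
$$\sum_{B_z\cap\theta B\neq\emptyset}\overline m_zV_z\lesssim m\big(m+\nu(Q)+X(\theta')\big).$$
We add \eqref{box} over the $O(K^2)$ squares and use \eqref{small}. The result is
\begin{align}
X(\theta)\lesssim\Lambda G^pm(m+\nu(Q))+G^{-p}X(\theta').\label{rec}
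\end{align}
Bernstein's inequality gives $X(2)\lesssim K^{n+2}m^3$. Since $G$ is a fixed power of $K$, a fixed number of iterations of \eqref{rec} yields
$$X(1)\lesssim\Lambda G^pm(m+\nu(Q)).$$

\emph{Step 3: conclusion.}
Let $\chi,w,I$ be as in $(S_{n+1})$, and split $\chi$ among the squares $B_z$. The squares whose time interval is contained in $I$ contribute $O(X(1))$. The others which meet $I\times\R$ lie in $O(1)$ time layers. For these we write $w$, modulo $\operatorname{span}\{1,\xi,\omega\}$, as a sum of steps of width $1/100$, and use \eqref{conv} and $(S_n)$. By Lemma \ref{stab} and \eqref{e1}, the resulting cells satisfy
$$\sum_{Q'}\big(m(Q')+\nu(Q')\big)\lesssim m+\sum_ze_z.$$
Their contribution is thus $O(\Lambda m(m+\nu(Q)))$. Since $\Lambda G^p\leq\Lambda_{n+1}$, $(S_{n+1})$ follows.\qed\\

We now specialize to periodic waves. Let $J_*:=[1-\frac1{400},1+\frac1{400}]$, $r_*:=10^{-5}$ and $\ell=400K^6$.

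\begin{corollary}\label{C3} Suppose also that $v$ and $F$ are $L$-periodic in $x$, that $K^{21}\leq|I_0|\leq L/K$ and $L\leq K^{n_*}$, and that $m:=\sup_t\int_0^L|v|^2dx\leq K^{-110}$. There is a fixed $\delta>0$ such that, with $Y:=\nu(I_0\times[0,2L],\R,\delta)$, the following holds.

(a) Let $Q$ be a cell of fixed width $r\leq r_*$, with $\xi_0\in2J_*$ and $T\gtrsim K^{12}$. Then \eqref{st} holds with $\nu'(Q)$ replaced by $\nu_*(10B)$. Here $\nu_*$ is given, as in Lemma \ref{cross}, by a periodic positive measure whose mass per period is $O(m+Y)$.

(b) If $w$ is a fixed bump on $J_*$ and $I\subset I_0$, then
$$\Big|\int_I\int_0^L\cM[\Omega_w\psi_{r_*}]\,dx\,dt\Big|\lesssim K^{101}m(m+Y).$$
\end{corollary}
\begin{proof}
Let $\nu_*$ be $\nu(\cdot,3J_*,G^{-3})$ with the integrals restricted to $|x-y|\leq|I_0|$. Apply Lemma \ref{fine}, with $n=n_*$ and $\rho=1$, in the variables normalized to $J_*$. We do so on boxes of duration $\sim|I_0|$ which cover one period. On each box $\mu\lesssim m$, and the values of $\bmu$ add up to $O(m)$. So the mass of $\nu_*$ per period is $O(Y+K^{30}m^2)$. Part (a) now follows from Lemma \ref{stab}.

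For (b), use a partition of unity attached to cells $Q$ of width $r_*$ and duration $|I_0|$. By (a), $\sum_Q(m(Q)+\nu(Q))\lesssim m+Y$. It remains to add \eqref{CS} and \eqref{main} over these cells.
\end{proof}

\section{A Priori Estimates}

Here we apply Corollary \ref{C3} at every frequency of a solution of \eqref{NLS}. This gives a bilinear estimate for separated frequencies (Lemma \ref{bil}), and then an energy estimate with a gain of derivatives (Lemma \ref{EE}).\\

Let $\alpha,\sigma,s$ be as in Theorem \ref{TC}, and set
$$\gamma:=2\sigma+\alpha-1\in(0,\alpha),\qquad\kappa:=\gamma^2(1-\alpha)/1000,\qquad n_*:=\lceil10/\kappa\rceil.$$
Let $u\in C([0,t_1];H^s(\T))$ solve \eqref{NLS}, where $0<\tau\leq t_1\leq1$, and suppose that $\|u(t)\|_{H^\sigma}\leq E$ on $[0,t_1]$. Fix $s'\in[\sigma,s)$. Constants may depend on $\alpha,\sigma,s,s',\tau$ and $E$, but not otherwise on $u$. Put
$$b:=1+\sup_{t\leq t_1,\ N\geq1}N^{2s'}\big\|1_{N\leq|D|\leq2N}\,u(t)\big\|_{L^2}^2<\infty,\qquad m_N:=\min\{N^{-2\sigma},bN^{-2s'}\}.$$

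Fix a smooth $P$, equal to $1$ on $[0.5,1.5]$ and supported in $[0.4,1.6]$. For a large real number $N$ let
$$\widetilde u:=P(D/N)u,\qquad v(t,x):=N^{-\alpha/2}\widetilde u(t/N^\alpha,x/N),\qquad K:=N^\kappa.$$
Then $v$ has period $2\pi N$ and solves \eqref{model} on $I_0=[0,N^\alpha t_1]$. The forcing $F$ is the rescaling of
$$F_N:=P^\flat(D/N)\big(|u|^2u-|\widetilde u|^2\widetilde u\big).$$
It is bounded by $K^{n_*}$, because $H^\sigma\subset L^3$. The mass of $v$ per period is $O(N^{1-\alpha}m_N)=O(N^{-\gamma})$. Hence Corollary \ref{C3} applies for $N\geq N_0$. Negative frequencies are treated by the reflection $x\mapsto-x$.

Let $Y_N$ be the sum, over the two signs, of $N^{\alpha-1}Y$. This is $Y$ in the original units, so that
\begin{align}
Y_N\lesssim\log N\,\sum_\pm\sup_h\int_0^{t_1}\!\!\int_\T\Big(|F_N(x+h)|\,|P^\flat(D/N)u(x)|+\sum_{(A,A')}|\widetilde u_A(x+h)\widetilde u_{A'}(x)|^2\Big)dx\,dt.\label{YN}
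\end{align}
The inner sum has $O(1)$ terms, each with $\operatorname{dist}(A,A')\gtrsim N$.

By a \emph{piece of size $M$} we mean a function $w(D/M)u$, where $w$ is a smooth cutoff with fixed bounds, supported in $|\xi|\sim1$ (in $|\xi|\lesssim1$ if $M=1$). Two pieces of sizes $M\lesssim H$ are \emph{separated} if the distance between the supports of their multipliers is $\gtrsim H$.

\begin{lemma}\label{bil} If $N_0$ is large enough, then $Y_N\lesssim bN^{2\kappa-2s'}$ for $N\geq N_0$. Moreover, separated pieces $u_1,u_2$ of sizes $M\lesssim H$ satisfy
\begin{align}
\sup_h\|u_1(\cdot+h)\,u_2\|_{L^2([0,t_1]\times\T)}^2\lesssim M^{-\gamma/2}H^{2\kappa-2s'}b.\label{bilin}
\end{align}
\end{lemma}
\begin{proof}
Let $R$ be the left side of \eqref{bilin}. Bernstein's inequality gives
\begin{align}
R\lesssim MH^{-2s'}b.\label{triv}
\end{align}
Suppose that $M,H\geq CN_0$. After splitting each piece into $O(1)$ parts, and changing $M,H$ by bounded factors, we may assume that $M\leq H$ and that the multipliers are supported in $\pm M(\frac12J_*)$ and $\pm H(\frac12J_*)$. We may also assume that they are supported in intervals whose fourfold dilates are still separated. The group velocities on these dilates are $O(M^{\alpha-1})$, and they differ by $\gtrsim M^{\alpha-1}$.

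We divide the space variable by $M^{\alpha-1}$ and apply Lemma \ref{cross} to the densities of the two waves, the first one translated by $h$. We take $L_0=M^{12\kappa-\alpha}$, $L_1=t_1$, and the value of $G$ which corresponds to $M$. In the time units of the frequency $N\in\{M,H\}$, the time $L_0$ is at least $N^{12\kappa}$. Hence \eqref{beam} follows from Corollary \ref{C3}(a), by covering the squares with cells of bounded overlap.

By \eqref{bern}, the integral of $|u_1(\cdot+h)u_2|^2$ over a square of side $L_0$ is $O(L_0M\mu_1\mu_2)$. Adding over the squares of side $t_1$ which cover $[0,t_1]\times\T$, we obtain
\begin{align}
R\lesssim M^{1-\alpha+12\kappa}\big(m_M(m_H+Y_H)+m_H(m_M+Y_M)\big).\label{R}
\end{align}
The negligible errors of each wave are absorbed by the corresponding $m_N$.

Let $y:=\sup_{N\geq N_0}N^{2s'-2\kappa}Y_N$. It is finite by \eqref{YN}, since $H^s$ is an algebra. We first treat the case $s'=\sigma$, in which $b\lesssim1$. For general $s'$ we may then use the resulting bound $Y_M\lesssim M^{2\kappa-2\sigma}$. In either case \eqref{R} gives
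\begin{align}
R\lesssim M^{-\gamma/2}H^{2\kappa-2s'}(b+y).\label{R2}
\end{align}

We insert these bounds in \eqref{YN}. Let $\xi_1,\xi_2,\xi_3$ be the input frequencies in $F_N$. If $\xi_1,\xi_3\in[0.8N,1.2N]$, then $\xi_2\in[0.5N,1.5N]$, and the two cubic terms cancel. So we may assume that
$$H:=|\xi_1-N|\geq\max\{0.2N,|\xi_3-N|\}.$$
Then all the frequencies are $O(H)$. Also $|\xi_2-\xi_3|\geq H/2$, and $\xi_1$ is at distance at least $H/2$ from $[0.9N,1.1N]$. Decompose each factor dyadically, and split the pieces of size $\sim H$ into $O(1)$ shorter intervals. Each term of \eqref{YN} is then a product of two separated pairs whose larger sizes are $\sim H\gtrsim N$. The multiplier $P^\flat(D/N)$ only introduces an average of translations.

We apply the Cauchy-Schwarz inequality. Let $M_*:=\max\{CN_0,N^\kappa\}$. We use \eqref{triv} when the smaller size is at most $M_*$, and \eqref{R2} otherwise. Summing over the dyadic sizes gives
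$$Y_N\lesssim\log N\,\big(M_*b+M_*^{-\gamma/2}N^{2\kappa}(b+y)\big)N^{-2s'}.$$
As $N_0\to\infty$, $M_*^{-\gamma/2}\log N\to0$ uniformly in $N\geq N_0$. Hence $y\leq C(N_0)b+y/2$ for large $N_0$, so $y\lesssim b$. Now \eqref{bilin} follows from \eqref{R2}, and from \eqref{triv} for bounded $M$.
\end{proof}

\begin{lemma}\label{EE} Let $s':=\max\{\sigma,s-\kappa/4\}$. Then, for $0\leq t\leq t_1$,
\begin{align}
\|u(t)\|_{\dot H^s}^2\leq\|u(0)\|_{\dot H^s}^2+C\big(1+\|u(0)\|_{H^{s'}}^2\big).\label{ENER}
\end{align}
\end{lemma}
\begin{proof}
Fix a nonzero bump $w\geq0$ on $J_*$, and let $w_N:=w(\cdot/N)$ and $E_N:=\int_\T\bar u\,w_N(D)u\,dx$. We first prove that
\begin{align}
|E_N(t)-E_N(0)|\lesssim N^{-2s'-\kappa}b\qquad(N\geq N_0).\label{flux}
\end{align}
With the forms now formed with $u$,
$$E_N'=2\operatorname{Im}\int_\T\cM[w_N(\xi_4)]\,dx=\frac i2\int_\T\cM[\Omega_{w_N}\psi_{r_*N}]\,dx+2\operatorname{Im}\int_\T\cM[w_N(\xi_4)(1-\psi_{r_*N})]\,dx .$$
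By Corollary \ref{C3}(b) and Lemma \ref{bil}, the time integral of the first term is
$$O\big(N^{101\kappa-\gamma}(m_N+Y_N)\big)=O\big(N^{103\kappa-\gamma-2s'}b\big).$$

In the second term let $L:=N^{\gamma/10}$. Write each of the first three factors as $u_{\rm lo}+u_{\rm hi}$, where $u_{\rm lo}$ is a smooth projection to $|\xi|\lesssim L$.

Consider first the terms with at most one factor $u_{\rm lo}$. By symmetry we may assume that $H:=|\xi_1-\xi_4|\gtrsim|\xi_3-\xi_4|$. Then $H\gtrsim N$, all the frequencies are $O(H)$, and $|\xi_2-\xi_3|=H$. As in the previous proof, we obtain two separated pairs. In at least one of them the smaller size is $\gtrsim L$. By \eqref{bilin}, these terms contribute $O(L^{-\gamma/4}N^{2\kappa-2s'}b)$, which is admissible since $3\kappa\leq\gamma^2/40$.

In the remaining terms $\psi_{r_*N}=0$, and their sum is
$$2\operatorname{Im}\int_\T\big(2|u_{\rm lo}|^2u+u_{\rm lo}^2\bar u\big)\,\overline{w_N(D)u}\,dx.$$
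The first part is a commutator of $w_N(D)$ with the real function $|u_{\rm lo}|^2$, so it is $O(L^2N^{-1}m_N)$. For the second part we integrate by parts in time. We need the bound
\begin{align}
\big\|1_{|D|\sim N}(|u|^2u)\big\|_{L^2}\lesssim N^{1-2\sigma-s'}b^{1/2}=N^{\alpha-\gamma-s'}b^{1/2}.\label{crude}
\end{align}
If the three inputs have size $O(N)$, we put the largest in $L^2$ and the other two in $L^\infty$. If two inputs have size $H\gg N$, the product is $O(H^{1/2-2\sigma-s'}b^{1/2})$ in $L^1$. This is summable in $H$ since $\sigma>1/6$, and Bernstein's inequality gives \eqref{crude}.

Now let $U:=\int_\T u_{\rm lo}^2\,\bar u\,\overline{|D|^{-\alpha}w_N(D)u}\,dx$. Then $U=O(LN^{-\alpha}m_N)$, and the first derivatives of $u_{\rm lo}^2$ in $t$ and $x$ are $O(L^2)$ in $L^\infty$. The equation and \eqref{crude} give
$$U'=2i\int_\T u_{\rm lo}^2\,\bar u\,\overline{w_N(D)u}\,dx+O\big(L^2N^{-\gamma-2s'}b\big).$$
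Integrating this identity completes the proof of \eqref{flux}. The same estimate holds at negative frequencies.

The mass of $u$ on $N\leq|\xi|\leq2N$ is controlled by $O(1)$ of the quantities $E_{N'}$, with $N'\sim N$ and both signs. Thus, for large $N_1$,
$$b\leq C(N_1)+C\|u(0)\|_{H^{s'}}^2+CN_1^{-\kappa}b,$$
and so $b\lesssim1+\|u(0)\|_{H^{s'}}^2$. Finally, the sum over both signs of $\int_0^\infty N^{2s}E_N\,dN/N$ is a constant multiple of $\|u\|_{\dot H^s}^2$. The range $N\leq N_0$ contributes $O(1)$. For $N\geq N_0$ we integrate \eqref{flux}, using $2s-2s'<\kappa$. This gives \eqref{ENER}.
\end{proof}

\section{Proof of Theorems \ref{TP} and \ref{TC}}

The contraction principle in the algebra $H^s(\T)$ gives the following standard result.

\begin{lemma}\label{LWP} Let $0<\alpha<1$ and $s>1/2$. For $u_0\in H^s(\T)$, the IVP \eqref{NLS} has a unique solution in $C([-T,T];H^s(\T))$, where $T>0$ depends only on $s$ and an upper bound for $\|u_0\|_{H^s}$. The solution depends on $u_0$ in a Lipschitz way on bounded sets, and it conserves mass and energy.
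\end{lemma}

\subsection{Proof of Theorem \ref{TC}}
After a translation in time we may assume $T^*\leq1$. Apply Lemma \ref{EE} with $\tau=T^*/2$ and any $t_1\in[\tau,T^*)$. The constant in \eqref{ENER} does not depend on $t_1$. Hence $u$ is bounded in $H^s(\T)$ on $[0,T^*)$, and Lemma \ref{LWP} extends it beyond $T^*$.\qed

\subsection{Proof of Theorem \ref{TP}}
Take $\sigma=\alpha/2$. Since $1/2<\alpha<1$, this exponent satisfies the hypothesis of Theorem \ref{TC}. The conservation laws bound $\|u(t)\|_{H^\sigma}$ in terms of $\|u_0\|_{H^s}$. So the solution exists for all $t\geq0$. Negative times follow from the symmetry $u(t)\mapsto\bar u(-t)$.

Let $x_k:=1+\|u_0\|_{L^2}^2+\|u(k)\|_{\dot H^s}^2$. Apply Lemma \ref{EE} on $[k,k+1]$, and interpolate $H^{s'}$ between $H^\sigma$ and $H^s$. We obtain
$$x_{k+1}\leq x_k+Cx_k^{1-\vartheta},\qquad\vartheta:=\frac{s-s'}{s-\sigma}\geq\frac\kappa{4s}.$$
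By concavity, $x_{k+1}^\vartheta\leq x_k^\vartheta+C$. Using \eqref{ENER} once more between consecutive integers, we conclude that
$$\|u(t)\|_{H^s}\leq C(1+|t|)^{2s/\kappa}.$$
Here $\kappa$ depends only on $\alpha$, and $C$ is uniform on bounded sets of data. The Lipschitz dependence on $[-T,T]$ then follows by iterating Lemma \ref{LWP}.\qed

\end{document}
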